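# Beauville's splitting principle for varieties of generalized Kummer type

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $K$ be a projective hyper-Kähler manifold of $\mathrm{Kum}^n$-type and let $\Gamma$ be its group of translations. We prove that the Chow motive of $K/\Gamma$, with its intersection product and Chern classes, is the canonical lift of its cohomology in the sense of O'Sullivan. When $n+1$ is prime or $n=3$, we prove the same for $K$ itself. There is no assumption on the polarization or the Picard rank. In particular, multiplicative Chow–Künneth decompositions exist throughout infinitely many deformation types of hyper-Kähler manifolds. The proof rests on a rigidity property of Lagrangian cycles, applied to spaces of extensions on a noncommutative abelian surface.

## 1. Introduction

In 1986, Beauville showed that the rational Chow ring of an abelian variety has a second grading, given by the eigenspaces of the multiplication maps [B86]. He and Voisin later found the same phenomenon on K3 surfaces, where no such maps exist [BV]. This led him to predict that the Chow ring of every projective hyper-Kähler manifold splits in a similar way [B07]. Shen and Vial [SV] formulated the prediction as the existence of a *multiplicative Chow–Künneth decomposition*.

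The generalized Kummer varieties $K^n(A)$ have such a decomposition [FTV], but a very general polarized deformation of $K^n(A)$ does not come from an abelian surface. Using the hyper-Kummer construction, Floccari and Fu [FF1] proved one consequence of the prediction for all varieties of $\mathrm{Kum}^3$-type: the subring generated by divisors injects into cohomology. Homological motives of Kummer type have since been treated in all dimensions, together with the Hodge conjecture [FF2, WW]. Here we study the intersection product modulo rational equivalence. For a conjectural approach to the $\mathrm{K3}^{[n]}$-type, see [MSY].

We work over $\mathbb C$, with rational coefficients and contravariant motives.

### 1.1. Facts on abelian motives

By Kimura [Ki], a homologically trivial endomorphism of a Chow motive of abelian type is nilpotent. By O'Sullivan [OS], the projection from Chow motives of abelian type to homological motives has a tensor section $\ell$, given by symmetrically distinguished cycles. Morphisms in the image of $\ell$ are called *distinguished*. A *marking* of a Chow motive is an isomorphism with an object in the image of $\ell$.

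Following Fu and Vial [FV], a variety $X$ *satisfies* $(\star)$ if $\mathfrak h(X)$ has a marking for which the intersection product and the Chern classes are distinguished. They show that $(\star)$ has two consequences:

* $X$ has a self-dual multiplicative Chow–Künneth decomposition.
* For every $m$, the distinguished cycles form a subring of $\mathrm{CH}^*(X^m)$ which maps isomorphically onto the algebraic cohomology. It contains the diagonals and the Chern classes.

They conjecture $(\star)$ for all projective hyper-Kähler manifolds, and prove it for $K^n(A)$.

### 1.2. Results on varieties of generalized Kummer type

Let $K$ be projective of $\mathrm{Kum}^n$-type, with $n\ge2$, and put $N=n+1$. Let $\Gamma\cong(\mathbb Z/N)^4$ be the group of automorphisms acting trivially on $H^2$ and $H^3$.

**Theorem 1** (The invariant part). *For every $n$, the algebra $\mathfrak h(K/\Gamma)=\mathfrak h(K)^\Gamma$ has a marking for which the product and the Chern classes of $K$ are distinguished.*

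**Theorem 2** (The splitting principle). *If $n+1$ is prime or $n=3$, then every projective manifold of $\mathrm{Kum}^n$-type satisfies $(\star)$.*

For the other values of $n$, our arguments do not control the products of non-invariant classes, and we do not prove $(\star)$ for $K$.

### 1.3. Applications to algebraic cycles

Divisors on $K$ are invariant and determined by their cohomology classes, so they are distinguished. The theorems therefore give the following.

**Corollary 3.** *For every $n$, the subring of $\mathrm{CH}^*(K)$ generated by divisors and Chern classes injects into cohomology. If $n+1$ is prime or $n=3$, then moreover:*

1. *$K$ has a self-dual multiplicative Chow–Künneth decomposition;*
2. *for every $m$, the subring of $\mathrm{CH}^*(K^m)$ generated by divisors, Chern classes and diagonals injects into cohomology;*
3. *any algebra isomorphism between the homological motives of two such varieties lifts to their Chow motives.*

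Combining (3) with the Torelli-type theorem of [FF1], two varieties of $\mathrm{Kum}^3$-type with Hodge isometric $H^2(-,\mathbb Q)$ have isomorphic Chow rings.

### 1.4. The method

Section 2 realizes a very general $K$ inside a moduli space of objects on a noncommutative abelian surface. The construction of these categories is due to Bayer, Perry, Pertusi and Zhao, and is described in [Per]; we prove what we need about it.

Section 3 shows that a half-dimensional cycle killed by the transcendental motive is determined by its cohomology class. This combines Voisin's view of coisotropic classes [V16] with the use of the generalized Hodge conjecture for abelian varieties, as in [Vi].

Section 4 produces such cycles from exact triangles. They are relatives of Nakajima's correspondences and of Voisin's triangle varieties [V22], and the residue formula for their action is familiar from Joyce's vertex algebras [Jo]. Section 5 shows that they generate all of the invariant cohomology. Section 6 deduces Theorem 1 by an induction in the style of [EGL]. Section 7 treats the non-invariant part.

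## 2. Noncommutative abelian surfaces

### 2.1. Facts on abelian surfaces

Let $A$ be an abelian surface. Put $\mathbb H=H^*(A,\mathbb Q)$ and $\Lambda=H^{\rm ev}(A,\mathbb Z)\cong \mathrm U^{\oplus4}$, with the Mukai pairing. We use three known results.

**(F1)** [Br, Y01, MYY]. Every positive definite plane in $\Lambda_{\rm alg}\otimes\mathbb R$, suitably oriented, gives the central charge of a stability condition. Let $w$ be a primitive vector in this plane with no strictly semistable objects. The moduli space $M_w$ is connected, smooth, projective and symplectic, of dimension $w^2+2$. A nonzero vector of the plane orthogonal to $w$ gives an ample or anti-ample class on $M_w$.

The group $J=A\times\widehat A$ acts, and $M_w=(K_w\times J)/\Gamma_w$, where $K_w$ is the Albanese fibre and $\Gamma_w\subset J$ is finite. The fibre $K_w$ is a point if $w^2=2$ and a K3 surface if $w^2=4$. If $w^2=2n+2\geq6$, it is of $\mathrm{Kum}^n$-type, with $H^2(K_w,\mathbb Z)=w^\perp$ and $\Gamma_w=\Gamma$.

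**(F2)** [Y01, M23]. Let $w^2\geq6$, and identify the Mukai lattices of abelian surfaces by parallel transport. An element of $\mathrm{SO}^+(\Lambda)$ carrying $w$ to $w'$ induces a parallel transport from $K_w$ to $K_{w'}$, compatible with the translation groups through the spin representation. The normalized Chern character of the universal object on $K_w\times A$ is invariant under $\mathrm{Spin}(w^\perp)$, which acts on $H^*(K_w,\mathbb C)^\Gamma$ by ring automorphisms.

**(F3)** [MYY, Y16, PR]. Let $w^2\geq4$, with $w$ not necessarily primitive. The space of stable objects of class $w$, if nonempty, is irreducible. On a smooth compactification, the holomorphic forms are generated by the symplectic form and the $1$-forms pulled back from $A\times\widehat A$. For imprimitive $w$, this uses that the space is birational to a Gieseker moduli space.

Universal objects may be twisted by Brauer classes. Their rational Chern characters are defined up to the exponential of a divisor class, and we suppress the twists.

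### 2.2. Admissible families

An object is *simple* if its endomorphisms are scalar and its negative self-extensions vanish. Consider the following data over a smooth pointed variety $(B,0)$.

**(a)** A smooth proper $B$-linear category $\mathcal A$ with Serre functor $[2]$, and an involution $\iota$, such that $\mathcal A_0=\mathrm D^b(A)$ and $\iota_0=(-1)^*$.

**(b)** A positive definite lattice $Q$ of rank $2$ which is an orthogonal direct summand of $\Lambda_{\rm alg}$. We put $T=Q^\perp\subset\Lambda_{\mathbb Q}$.

**(c)** We require simple objects of $\mathcal A_0$ with class in $Q$ to be unobstructed over $B$.

We freely replace $B$ by étale neighbourhoods of $0$. Three constructions then extend from the special fibre.

*Moduli spaces.* Use the stability condition given by the plane $Q_{\mathbb R}$. By (b), the projection to this plane sends $\Lambda_{\rm alg}$ into $Q$. Thus (F1) applies to every primitive $w\in Q$. Simple objects form an algebraic space over $B$ [TV], smooth along $M_w$ by (c). The ample class is a determinant against an object with class in $Q$, so it extends. By Grothendieck existence and Artin approximation, $M_w$ extends to an open subspace which is smooth and projective over $B$. Distinct points of a fibre have no morphisms between them, since this holds on the special fibre.

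*Translations.* The automorphisms of $\mathcal A$ form a group space with Lie algebra $\mathrm{HH}^1\cong\mathrm{HH}_1$. This is a vector bundle compatible with base change [Ma], so the identity component is smooth. Its special fibre is $A\times\widehat A$, so it is an abelian scheme $J\to B$. Write $\tau_j$ for the autoequivalence given by $j\in J$. The presentation $M_w=(K_w\times J)/\Gamma_w$ extends, and we choose $K_w$ stable under $\iota$.

*Orthogonality.* The family $\tau$ defines a functor from endofunctors of $\mathcal A$ to twisted complexes on $J$. On the special fibre it is the Fourier–Mukai equivalence between $A\times A$ and $A\times\widehat A$. Hence it is an equivalence near $0$. Applying it to functors of the form $R\mathrm{Hom}(F,-)\otimes E$ gives, in families,
$$R\mathrm{Hom}_J\big(R\mathrm{Hom}(E,\tau F),R\mathrm{Hom}(E',\tau F')\big)\cong R\mathrm{Hom}(E',E)\otimes R\mathrm{Hom}(F,F').\tag{2.1}$$

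**Definition 2.1.** The family is *admissible* if (a)–(c) hold and the very general fibre of $J$ is of Weil type, with discriminant $1$ and Hodge group $\mathrm{SU}(2,2)$.

**Proposition 2.2.** *For every polarized $(K,h)$ of $\mathrm{Kum}^n$-type, there are an admissible family and a primitive $v\in Q$ such that $K_v\to B$ is a locally complete polarized family, deformation equivalent to $(K,h)$. Given $\gamma\in\Gamma$ of prime order, one can arrange that the equivariant category $\mathcal A^\gamma$ is admissible too.*

*Proof. The special fibre.* Deform $K$ to a generalized Kummer variety. This identifies $H^2(K,\mathbb Z)$ with $v^\perp\subset\Lambda$, where $v^2=2N$. Let $Q$ be the saturation of $\langle v,h\rangle$. Write $\Lambda=\mathrm U^{\oplus2}\oplus\mathrm U^{\oplus2}$ with $Q$ in the first summand. In a hyperbolic basis of the second, put
$$b=e_1-Nf_1,\qquad b'=f_1+e_2-Nf_2.$$
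The lattice $P=\langle b,b'\rangle$ is primitive and negative definite, and does not represent $-4$.

Choose a very general period orthogonal to $Q\oplus P$, in the same component of the period domain of $T$ as that of $K$. The vector $v+b$ is isotropic and pairs to $1$ with $b'$, so it lies in an algebraic hyperbolic plane. An element of $\mathrm{SO}^+(\Lambda)$ carries this plane to $H^0\oplus H^4$ and $v+b$ to the point class. By surjectivity of the period map for $2$-tori, the period is then that of an abelian surface $A$ with $\Lambda_{\rm alg}=Q\oplus P$. This gives (b). By (F1), (F2) and the Torelli theorem, $(K_v,h)$ is deformation equivalent to $(K,h)$.

*The deformation.* The category $\mathrm D^b([A/{\pm1}])\cong\mathrm D^b(\mathrm{Km}\,A)$ has a residual involution $\epsilon$, whose equivariant category is $\mathrm D^b(A)$. Let $\widetilde T$ be the primitive sublattice of the K3 Mukai lattice spanned rationally by the image of $T$. It has no algebraic $(-2)$-class, since such a class would pull back to a vector of square $-4$ in $P$.

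The lattice $\widetilde T^\perp$ is algebraic, of signature $(2,16)$ and discriminant length at most $6$. Hence it splits as $\mathrm U\oplus P_1$. After a derived equivalence we may work on a K3 surface $S_0$ with $\mathrm U=H^0\oplus H^4$. After spherical twists, $P_1$ contains an ample class. Let $S\to B$ be a locally complete $P_1$-polarized deformation of $S_0$.

The class of the kernel of $\epsilon$ remains Hodge on $B$. The kernel of an equivalence between varieties with trivial canonical bundle is semiregular, because Hochschild cohomology surjects onto its self-extensions. So $\epsilon$ deforms [BF, Pr, Pe]. Its square is the identity, since $\mathrm{HH}^1(S_0)=0$. The obstruction to a coherent group action is a torsion class that vanishes at $0$, hence near $0$ (compare [BP]). Let $\mathcal A$ be the equivariant category and $\iota$ its residual involution. As $\epsilon$ is symplectic, (a) holds.

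For a simple object $F$ with class in $Q$, forgetting the linearization and taking the trace maps $\mathrm{Ext}^2(F,F)$ isomorphically to $H^2(\mathcal O_{S_0})$, by Serre duality. This sends the obstruction of $F$ to that of a line bundle with class in $P_1$. Hence (c) holds.

The universal object gives a morphism of variations of Hodge structure from $\widetilde T$ to $H^2(K_v)$, so $K_v\to B$ is locally complete. By (2.1) it also gives a morphism from $H^1(J)$ to $H^3(K_v)(1)$. This is bijective on the special fibre, where the Künneth components of the universal class generate the cohomology of $M_v$ [M02]. Thus $J$ is isogenous to the intermediate Jacobian of $K_v$, and admissibility follows from [OG, M23].

*The equivariant category.* Let $\gamma$ have prime order $q$. It acts on $H^*(A,\mathbb Z/q)$ by Clifford multiplication, and $\gamma\in\Gamma_v$ means that it kills $v$. Its kernel $I\subset\Lambda/q$ is maximal isotropic. Since $I\subset v^\perp$, its projection to the first summand has a nonzero kernel. Changing the hyperbolic basis of the second summand, we may therefore assume $b\in I$. Then $\gamma$ kills the point class, so $\gamma\in\widehat A$.

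Consequently $\mathcal A_0^\gamma=\mathrm D^b(A')$ for a cyclic étale cover $A'\to A$. Push-forward identifies the Mukai lattice of $A'$ with the preimage of $I$, with the form divided by $q$. Its intersection with $P$ is $\langle b,qb'\rangle$, which is unimodular at $q$. So it splits off at $q$, and (b) holds for $A'$. The action of the dihedral group $\langle\gamma,\iota\rangle$ extends as above, giving (a), and the same trace argument gives (c). Each $\tau_j$ commutes with $\gamma$ and lifts to $\mathcal A^\gamma$, so the two abelian schemes are isogenous. ∎

### 2.3. The very general fibre

Fix an admissible family. Only countably many étale neighbourhoods will occur. Choose a very general point of $B$, and a very general path from $0$ to it along which to identify cohomology. **From now on we work on this fibre unless stated otherwise.** We normalize Chern characters to be invariant under $\iota$, which acts on $J$ by $-1$.

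The Hodge conjecture holds for all powers of $J$ [M23, Fl2]. We therefore regard $\ell$ as a functor on the tensor category of Hodge structures generated by $H^1(J)$. A Hodge structure is *effective* if both of its Hodge indices are always nonnegative.

**Lemma 2.3.** *Let $U$ be effective. Then $\mathrm{CH}^0(\ell U)$ injects into $U$, and $\mathrm{Hom}(\ell U(-1),\mathbb 1)=0$. If $U$ has no part of weight $1$, every class in $\mathrm{CH}^1(\ell U)$ is distinguished.*

*Proof.* Over $\mathbb C$, the Hodge group is $\mathrm{SL}(W)$ and $H^1(J)=W\oplus W^*$. The representation of highest weight $a\varpi_1+b\varpi_2+c\varpi_3$ has Hodge level $a+2b+c$, and it occurs in $H^1(J)^{\otimes(a+2b+c)}$. So $\ell U$ is a distinguished summand of a sum of motives $\mathfrak h(J^k)$, for which the assertions are clear. ∎

Put $\kappa(E,F)=\mathrm{ch}\,R\mathrm{Hom}(E,\tau F)\in\mathrm{CH}^*(J)$. We use this notation also for families and, by linearity, for $0$-cycles on moduli spaces. Fix $E_0=E\oplus\iota E$ with $E$ in some $M_w$, and put $\Psi=\kappa(E_0,-)$.

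On the special fibre, Fourier–Mukai duality shows that $\kappa$ induces an isomorphism
$$\mathbb H\otimes\mathbb H\xrightarrow{\sim}H^*(J).\tag{2.2}$$
Thus $\Psi$ embeds $\mathbb H$ in $H^*(J)$. By (2.1), composing $\Psi$ with its adjoint and dividing by $\chi(E_0,E_0)$ gives an ungraded algebraic projector $\Pi$ onto the image. Hence the Hodge group acts on $\mathbb H$. It fixes $Q$, and $T_{\mathbb C}\cong\bigwedge^2W$ and $\mathbb H^{\rm odd}\cong H^1(J)$. We give $T$ weight $2$ and put $\mathfrak t=\ell(T)$.

Applying $\Pi\Psi$ to a family of objects defines its Chern character $p=\sum p_k$, where $p_k\in H^k(\text{base})\otimes\mathbb H$. It is additive in triangles. For the universal object on $M_w$ we write $p^w$, normalized by $(p^w_2,w)=0$. By transport from the special fibre, $R\mathrm{Hom}$ of universal objects has Chern character $-\langle p^u,p^w\rangle$, where $\langle\,,\rangle$ is the Mukai pairing with the usual signs. Translation acts on $p$ by an element $\tau\in H^*(J)\otimes\mathrm{End}(\mathbb H)$.

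**Lemma 2.4.** *The motive $\mathfrak h(M_w)$ lies in the thick tensor category generated by $\mathfrak h(J)$. The coordinates of $p^w$ generate $H^*(M_w)$.*

*Proof.* Markman's formula [M02] expresses the diagonal as the Chern class $c_{w^2+2}(-R\mathrm{Hom}(\mathcal F,\mathcal F'))$; see [Bu] for twisted objects in $2$-Calabi–Yau categories. By (2.1), the Chern character of this complex is a multiple of $\int_J\Psi(\mathcal F)^\vee\Psi(\mathcal F')$. So the diagonal factors through twists of motives $\mathfrak h(J^k)$, by polynomials in $\Psi(\mathcal F)$ and $\Psi(\mathcal F')$. This is the argument of [Bu]. ∎

The motive $\mathfrak t\subset\mathfrak h^2(J)$ contains no divisor class. The Bloch–Srinivas argument therefore gives, for $Y$ smooth and projective:

**(2.3)** *A morphism $\mathfrak t\to\mathfrak h(Y)$ which vanishes at all points of a dense open subset is zero.*

**Lemma 2.5.** *There are $\iota$-invariant morphisms $\mu\colon\mathfrak t\to\mathfrak h(M_w)$ realizing $x\mapsto(x,p_2^w)$. The value $z(F)$ of $\mu$ at a point $F$ is an additive function of $[F]\in \mathrm K_0(\mathcal A)$. The pull-back of $\mu$ to $K_w\times J$ is the sum of $\mu|_{K_w}$ and a distinguished morphism $\omega_w\colon\mathfrak t\to\mathfrak h^2(J)$.*

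*Proof.* We have $\Psi(\tau_aF)(j)=e^{\delta(a,j)}\Psi(F)(a+j)$ for a symmetric divisor class $\delta$ on $J^2$. This action on $\mathfrak h(J)$ is distinguished, so it commutes with $\ell(\Pi)$. By [B86], $\mathrm{CH}^k(\mathfrak h^i(J))=0$ for $k>i$. We may thus write
$$\ell(\Pi)\Psi(F)=(w,\mathrm{alb}(F),z(F))\in Q_{\mathbb Q}\oplus\mathrm{CH}^1(\mathfrak h^1(J))\oplus\mathrm{CH}^2(\mathfrak t),$$
and translations act on this vector through $\ell(\tau)$. Here $\mathrm{CH}^2(\mathfrak t)=\mathrm{Hom}(\mathfrak t,\mathbb 1)$, and the same construction in families defines $\mu$.

The involution $\iota$ fixes $z$ and negates $\mathrm{alb}$. On $K_w$ the latter is constant, hence zero. The block $T\to T$ of $\tau$ is the identity plus terms which raise codimension, and these kill $z(F)$. In the block $Q\to T$, only the component in $H^2(J)$ can contribute to $\mathrm{CH}^2(\mathfrak t)$. So $z(\tau_aF)=z(F)+\omega_w(a)$ for $F\in K_w$, with $\omega_w$ distinguished. Apply (2.3). ∎

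## 3. Lagrangian cycles

Let $\sigma$ span $T^{2,0}$.

**Definition 3.1.** A *module* is a motive $L$ in the category generated by $\mathfrak h(J)$, with a morphism $e\colon\mathfrak t\otimes L\to L$. We require that $\sigma$ and $\bar\sigma$ commute on $H(L)$, and that every map $\sigma^k\colon H^{-k,j}(L)\to H^{k,j}(L)$ be bijective. A module is *standard* if $L$ and $e$ are in the image of $\ell$.

Tensor products and duals are defined as for representations of a Lie algebra. By hard Lefschetz for a symplectic form, multiplication by $\mu$ makes
$$L_w=\mathfrak h(M_w)\big(\tfrac12\dim M_w\big)$$
a module. By Lemma 2.5, $L_w=L'_w\otimes\mathfrak h(J)(2)$. Here $L'_w$ is a twist of $\mathfrak h(K_w)^{\Gamma_w}$, and the second factor is standard.

The operators $\sigma$ and $\bar\sigma$ generate an action of $\mathrm{SL}_2\times\mathrm{SL}_2$ on $H(L)_{\mathbb C}$, compatible with tensor products and morphisms. Call a subspace *stable* if it is preserved by this action and by the Hodge group. It is then preserved by the corresponding action for the special fibre, which is conjugate under the Hodge group.

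**Lemma 3.2** (Rigidity).

1. *A homologically trivial morphism of modules is zero.*
2. *Let $L$ be standard, and let $\xi\in\mathrm{CH}^1(L)$ be killed by $e$. If $\xi$ has no component of weight $1$, it is distinguished.*

*Proof.* Let $U\subset H(L)$ be the common kernel of $T$. Since $\sigma$ is injective on $H^{i,j}$ for $i<0$, the Hodge structure $U$ is effective. This gives (2), by Lemma 2.3.

For (1), duality reduces us to a morphism $\xi\colon\mathbb 1\to L$. Write $L\cong\ell U\oplus\ell U'$. The first component of $\xi$ vanishes by Lemma 2.3. The map $\ell U'\to\mathfrak t^\vee\otimes L$ induced by $e$ is injective in cohomology, so it has a retraction by nilpotence. Hence the second component vanishes too. ∎

For a module $L$, let $\mathcal B(L)\subset\mathrm{End}\,H(L)$ be the sum of the images of all morphisms from standard modules to $\underline{\mathrm{End}}(L)=L^\vee\otimes L$. The following properties are immediate.

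* $\mathcal B(L)$ is a stable subalgebra. It contains the endomorphisms of the module $L$, and it is everything if $L$ is standard.
* These algebras are closed under tensor products and partial traces. In particular, $\mathcal B(L_w)=\mathcal B(L'_w)\otimes\mathrm{End}\,H^*(J)$.
* For morphisms $f\colon L\to L'$ and $g\colon L'\to L$, we have $f\mathcal B(L)g\subset\mathcal B(L')$.
* $\mathcal B(L)$ does not change when $e$ is replaced by $-e$. Hence $\mathcal B(L_w)$ is closed under transposition for the Poincaré pairing.

**Lemma 3.3.** *If $\mathcal B(L)=\mathrm{End}\,H(L)$, where $L=L'_w$, then $L$ has a marking for which $\underline{\mathrm{End}}(L)$ is standard.*

*Proof.* Choose a morphism from a standard module to $\underline{\mathrm{End}}(L)$ which is surjective in cohomology. Its cohomological kernel defines a standard submodule, on which it vanishes by Lemma 3.2. We obtain an isomorphism of modules $\underline{\mathrm{End}}(\ell H(L))\to\underline{\mathrm{End}}(L)$. It is multiplicative, again by Lemma 3.2.

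The idempotent onto $H^0(K_w)$ thus cuts out a summand of $L$, which is a Tate motive by nilpotence. Applying the endomorphism algebra to this summand gives an isomorphism $\ell H(L)\cong L$ inducing the one above. ∎

## 4. Spaces of extensions

Let $u,v\in Q$ be primitive and linearly independent, and put $m=(u,v)$. Write $\mathcal E,\mathcal F$ for the universal objects on $M_u,M_v$. We first work over $B$.

After even shifts, and possibly exchanging $u$ and $v$, the phases on the special fibre satisfy $\phi(F)<\phi(E)<\phi(F)+1$. Then $\mathcal K=R\mathrm{Hom}(\mathcal E,\mathcal F)[1]$ is a two-term complex $\mathcal K^0\to\mathcal K^1$ of rank $m$. Nonsplit extensions $F\to G\to E$ are parametrized by the zero locus $\mathbb P\subset\mathbb P(\mathcal K^0)$ of the induced section of $\mathcal K^1(1)$. Its virtual dimension is half of $(u^2+2)+(v^2+2)+((u+v)^2+2)$.

Let $\pi\colon\mathbb P\to M_u\times M_v$ be the projection and let $\xi=c_1(\mathcal O(1))$. For a Chern character $\psi$ of integral rank, put
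$$\mathsf S_t(\psi)=t^{-\psi_0}\exp\sum_{k\geq1}(-1)^k(k-1)!\,\psi_k\,t^{-k}.$$
The projective bundle formula gives
$$\pi_*\big(f(\xi)\cap[\mathbb P]^{\rm vir}\big)=\mathrm{Res}_t\,f(t)\,\mathsf S_t(\mathrm{ch}\,\mathcal K).\tag{4.1}$$
The universal extension has class $[\mathcal F]+[\mathcal E(-1)]$. By Serre duality, exchanging $u$ and $v$ changes the formulas below only by signs.

**Lemma 4.1.** *On the special fibre, let $\Sigma\subset M_u\times M_v$ be the image of the locus of non-stable extensions.*

1. *If $u,v$ is a basis of $Q$, then $\Sigma$ is empty.*
2. *If $m=0$, then $\mathrm{codim}\,\Sigma\geq2$.*
3. *For fixed $v$ and $m$, the codimension of $\Sigma$ tends to infinity with $u^2$.*

*Proof.* Let a nonsplit extension $G$ have $k\geq2$ stable factors. Let $g_i\in Q$ be the projections of their classes. The phases lie between $\phi(F)$ and $\phi(E)$. Equality is impossible, since a stable quotient of phase $\phi(F)$, or a stable subobject of phase $\phi(E)$, would split the extension. Thus $g_i=a_iv+b_iu$, with $a_i,b_i>0$ and $\sum a_i=\sum b_i=1$. This proves (1).

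Over a generically finite cover of an open subset of a component of $\Sigma$, the factors form families. The holomorphic $2$-form attached to a family is additive in triangles. So the symplectic form of $M_u\times M_v$ has rank at most $\sum(g_i^2+2)$ on this component. Its rank is also at least $u^2+v^2+4-2c$, where $c$ is the codimension. Hence
$$c\geq\sum_{i<j}(g_i,g_j)-m+2-k.$$

If $m=0$, every $(g_i,g_j)$ is positive, which gives (2) for $k\geq3$. For $k=2$ we have $(g_1,g_2)=a_1a_2v^2+b_1b_2u^2$. The numbers $a_1v^2$ and $b_1u^2$ are integers, so each term is at least $1/2$. A sum equal to $1$ would force $u^2=v^2=2$ and $g_1^2=1$, which is impossible in an even lattice. So $(g_1,g_2)\geq2$.

For (3), let $\lambda_i=|\det(v,g_i)|\geq1$ and $\lambda=\sum\lambda_i=|\det(v,u)|$. We have
$$v^2(g_i,g_j)=(g_i,v)(g_j,v)+\mathrm{disc}(Q)\lambda_i\lambda_j.$$
Now $\sum|(g_i,v)|\leq v^2+|m|$, while $\sum_{i<j}\lambda_i\lambda_j\geq(k-1)\lambda/2$. As $\lambda\to\infty$, so does $c$. ∎

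Let $R$ be the ring of complex polynomial functions of $p=(p_0,p_1,\dots)$, with $p_0\in Q_{\mathbb C}$ and $(p_0,p_0)$ inverted, which are invariant under twisting $p\mapsto e^xp$. Evaluation at $p^w$ maps $R$ onto $H^*(M_w,\mathbb C)$. For $\alpha\in R$, put
$$D(\alpha;p,p')=\mathrm{Res}_t\;\alpha(p+e^{-t}p')\,\mathsf S_t\langle p',p\rangle.$$
This expression is invariant under twisting $p$ or $p'$.

**Proposition 4.2.** *Suppose that $u+v$ is also primitive. There is a morphism of modules $Y\colon L_{u+v}\to L_u\otimes L_v$ such that*
$$Y(\alpha(p^{u+v}))=\pm D(\alpha;p^v,p^u)$$
*in cohomological degrees less than $2\,\mathrm{codim}\,\Sigma$.*

*Proof.* The extensions which belong to $M_{u+v}$ form an open subset of $\mathbb P$ over $B$. By semicontinuity, the image of its complement on our fibre has codimension at least $\mathrm{codim}\,\Sigma$. Represent the virtual class on this open subset by a cycle, and let $Y$ be its closure in $M_{u+v}\times M_u\times M_v$. On a dense subset of each component we have $z(G)=z(E)+z(F)$. By (2.3), $Y$ is a morphism of modules. The formula follows from (4.1), up to a class supported on the image of the complement. ∎

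## 5. The module of a moduli space

We now prove the hypothesis of Lemma 3.3. In this section cohomology has complex coefficients.

**Theorem 5.1.** *For every primitive $w\in Q$, we have $\mathcal B(L_w)=\mathrm{End}\,H^*(M_w)$.*

Write $|\alpha\rangle\langle\beta|$ for the operator $x\mapsto\alpha\int\beta x$.

### 5.1. Theta divisors

**Proposition 5.2.** *For every primitive $v\in Q$, we have $|1\rangle\langle1|\in\mathcal B(L_v)$.*

*Proof.* We may assume $v^2>2$. Choose a primitive $u$ orthogonal to $v$; the sum $u+v$ need not be primitive. Put $M=M_u\times M_v$ and $d=\dim M$.

*Step 1: a self-correspondence.* Over $B$, the stable extensions of the special fibre have an open neighbourhood $\mathbb P^\circ\subset\mathbb P$ which maps to the smooth space of simple objects of class $u+v$. That space has relative dimension $d-2$. Take the refined pull-back of its diagonal to the virtual class of $\mathbb P^\circ\times_B\mathbb P^\circ$, close it up, and push it to $M\times_BM$.

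We obtain a relative cycle $Z$ of dimension $d$. By (2.3), it is an endomorphism of $L_u\otimes L_v$ on our fibre. We compute its action on the special fibre, and use that Hodge structure for the rest of the proof.

*Step 2: its action on $H^{*,1}$.* Let $X$ be a smooth compactification of the space of stable objects of class $u+v$. The closure of the virtual cycle is a correspondence $Y$ from $M$ to $X$, compatible with the symplectic forms.

Both $Z$ and $Y^tY$ are supported on an isotropic closed subset of $M\times M$. As classes on this subset they agree over $(M\setminus\Sigma)^2$. So they differ by Lagrangian subvarieties with one projection in $\Sigma$. Such a subvariety kills $H^{*,1}(M)$, by Lemma 4.1(2). Indeed, either its image has coniveau at least $2$, or it kills $H^{*,d-1}=\bar\sigma^{d/2-1}H^{*,1}$ and commutes with $\bar\sigma$.

Put $\Theta=Y^t(1)=-c_1(\mathcal K)$. Let $\Omega$ be the algebra generated by $\sigma$ and the four-dimensional space of $1$-forms coming from $X$. By (F3),
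$$Z(H^{*,1}(M))\subset Y^tH^{*,0}(X)=\Theta\cdot\Omega.\tag{5.1}$$
On $(K_u\times K_v)\times J^2$, write $\sigma=\sigma'+\omega$ and $\Theta=\Theta'+\Theta_J$. By (F1), $\Theta_J$ is the pull-back of an ample or anti-ample class by the difference map $J^2\to J$. By hard Lefschetz for $\omega$ and $\bar\omega$, there is $b\in H^{1,1}(J^2)$ with $\int b\,\Theta(\sigma\bar\sigma)^{d/2-1}\neq0$. Then $Y(b)$ is a nonzero constant, and we may assume $Z(b)=\Theta$.

*Step 3: its coefficients.* Consider the matrix coefficients of $Z$ with input and output in $H^{*,1}(J^2)$. They lie in $\mathcal B'=\mathcal B(L'_u\otimes L'_v)$, preserve the second Hodge index, and span a representation of the first $\mathrm{SL}_2$. By (5.1), they preserve the irreducible representation $E=\mathbb C[\sigma']$.

They are not all scalar on $E$. Otherwise the component of $Z(\sigma'b)$ in $E\otimes H^{*,1}(J^2)$ would be $\sigma'\Theta_J$. By (5.1) it has the form $\Theta_J(c\sigma'+c\omega+\nu)$, where $\nu$ is a $2$-form on $J^2$ of rank at most $4$. We would get $c=1$ and $\Theta_J(\omega+\nu)=0$. This is impossible, since $\Theta_J$ is injective on $H^2(J^2)$ and $\omega$ has rank $8$.

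An $\mathrm{SL}_2$-stable unital subalgebra of $\mathrm{End}(E)$ is either scalar or everything. Indeed, irreducibility forces its radical to vanish and its centre to be $\mathbb C$, and $E$ is not a nontrivial tensor product of representations. So $\mathcal B'$ contains an operator of bidegree $(2r,0)$ sending $1$ to $\sigma'^r$, where $2r=\dim(K_u\times K_v)$.

*Step 4: conclusion.* Take the complex conjugate of this operator, and conjugate it by the Weyl element of the first $\mathrm{SL}_2$. The result has bidegree $(0,2r)$ and sends $\sigma'^r$ to a nonzero top class. The product of the two operators is a nonzero multiple of $|\mathrm{pt}\rangle\langle\mathrm{pt}|$. Conjugating by both Weyl elements gives $|1\rangle\langle1|\in\mathcal B'$.

For general $g\in\mathrm{SL}_2\times\mathrm{SL}_2$, multiplying $|1\rangle\langle1|$ on the left by its $g$-conjugate gives $|g1\rangle\langle1|\in\mathcal B'$. Its partial trace over $L'_u$ is a nonzero multiple of $|g1\rangle\langle1|$ on $L'_v$. Let $g$ tend to the identity. ∎

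Put $\mathcal S_w=\mathcal B(L_w)\cdot1$. The proof shows that this subspace is stable. It has the form $\mathcal S'_w\otimes H^*(J)$, and it is closed under multiplication by $T$. Since $\mathcal B(L_w)$ is closed under transposition,
$$|\alpha\rangle\langle\beta|\in\mathcal B(L_w)\qquad\text{for all }\alpha,\beta\in\mathcal S_w.\tag{5.2}$$
It therefore suffices to prove that
$$\mathcal R=\{\alpha\in R:\alpha(p^w)\in\mathcal S_w\text{ for all primitive }w\}$$
is all of $R$. We know that $1\in\mathcal R$.

### 5.2. Test classes

Let $u^2\geq6$. The projection $H^*(K_u)^\Gamma\to H^{*,0}(K_u)=\mathbb C[s]/(s^{u^2/2})$ is a ring homomorphism. For reasons of Hodge type it sends $p^u$ to $u+sx$, with $x$ a nonzero isotropic vector. By (F2), such a homomorphism exists for every nonzero isotropic $x\in u^\perp_{\mathbb C}$.

For $i<u^2/2$, its coefficient of $s^i$ is the pairing with a *test class* $y_{x,i}$ of complementary degree. This class lies in the subalgebra generated by $H^2(K_u)$. If $x\in T_{\mathbb C}$, it lies in the subalgebra generated by $T$, hence in $\mathcal S_u$. Pairing with $y_{x,i}\otimes H^*(J)$ turns the formula of Proposition 4.2 into
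$$D_{u,x,i}(\alpha)=[s^i]\,D\big(\alpha;p^v,\tau(u+sx)\big)\in H^*(M_v)\otimes H^*(J).$$

**Lemma 5.3.** *Fix $v,m,i,i'$ and $\alpha\in\mathcal R$. Let $u^2$ be sufficiently large, with $(u,v)=m$ and with $u$ and $u+v$ primitive. Suppose that $y_{x,i},y_{x,i'}\in\mathcal S_u$, and that some component of $D_{u,x,i'}(1)$ is not orthogonal to $\mathcal S_v$. Then $D_{u,x,i}(\alpha)\in\mathcal S_v\otimes H^*(J)$.*

*Proof.* View $Y$ as a morphism $L_{u+v}\otimes L_u^\vee\to L_v$. By Lemma 4.1(3) and Proposition 4.2, the components $\beta$ of $D_{u,x,i}(\alpha)$ and $\beta'$ of $D_{u,x,i'}(1)$ lie in $Y(\mathcal S_{u+v}\otimes\mathcal S_u)$. Composing the operators (5.2) with $Y$ and $Y^t$ gives $|\beta\rangle\langle\beta'|\in\mathcal B(L_v)$. Apply this to an element of $\mathcal S_v$ not orthogonal to $\beta'$. ∎

There are enough such $u$. Write $(v,Q)=\delta\mathbb Z$, so that $\delta$ divides $\mathrm{disc}(Q)$. If $m\neq-v^2$ is an odd multiple of $\delta$, infinitely many $u$ with $(u,v)=m$ have both $u$ and $u+v$ primitive. Indeed, on this line we must avoid at most two residues modulo each of finitely many odd primes, and at most one modulo $2$.

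### 5.3. Proof of Theorem 5.1

Let $w\mapsto w^*$ be rotation by a right angle in $Q_{\mathbb R}$. Put $\eta=(p_0^*,p_2)\in R$, and write $u=\frac m{v^2}v+\lambda v^*$.

*Step 1. Given $k$, we have $(\eta|_{K_v})^k\in\mathcal S'_v$ for all but finitely many $v$.*

Choose $m\leq-k$ as above, bounded independently of $v$, and choose an isotropic $x\in T_{\mathbb C}$. Write $1-m=2i+k'$. The restriction of $D_{u,x,i}(1)$ to $0\in J$ is a polynomial in $\lambda$ of degree $k'$. Its leading coefficient is a nonzero multiple of $\mu(x)^i\eta^{k'}$.

For $k'\leq1$ and $v$ large, this coefficient pairs nontrivially with the algebra generated by $T$ and $H^*(J)$, because $\eta|_J\neq0$. So Lemma 5.3 applies for infinitely many $\lambda$. It gives $\mu(x)^i\eta^{k'}\in\mathcal S_v$ for all the pairs $(i,k')$. For $v$ large, hard Lefschetz on $H^*(M_v)/\mathcal S_v$ lets us cancel $\mu(x)^i$. Taking $k'=k$ or $k+1$, and passing to Künneth components, proves the claim.

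Consequently, for $u$ large, $\mathcal S_u$ contains all polynomials in $H^2(K_u)$ of any given degree. The Weyl elements preserve the subalgebra generated by $H^2(K_u)$ and reverse degrees. So, for fixed $i$ and large $u$, **every** test class $y_{x,i}$ lies in $\mathcal S_u$.

*Step 2. For $\alpha\in\mathcal R$ and all real $\lambda$, we have*
$$D(\alpha;p,\lambda\tau p_0^*)\in\mathcal R\otimes H^*(J).\tag{5.3}$$

Fix $v$ and take $m=-i<0$. Let $y\in Q_{\mathbb R}$ satisfy $(y,u)=0$ and $(y,v)=1$. Fix $a\in T_{\mathbb C}$ of square $1$, and put $x=y\pm\sqrt{-y^2}\,a$. Then $D_{u,x,i+1}(1)$ is a nonzero constant. By Step 1 and Lemma 5.3, $D_{u,x,i}(\alpha)$ lies in $\mathcal S_v\otimes H^*(J)$ for a Zariski dense set of pairs $(i,\lambda)$.

The expression under the residue has the form
$$t^{i}e^{\varepsilon s/t}\sum_js^jF_j(t),\qquad\varepsilon=\pm1.$$
The $F_j$ are rational in $u$ and $x$. Their number is bounded independently of $i$: the degree of $\alpha$ is fixed, and every other occurrence of $s$ comes with a class of positive degree on $M_v\times J$. Hence
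$$\varepsilon^i\,i!\,D_{u,x,i}(\alpha)=\sum_j\varepsilon^j\,i(i-1)\cdots(i-j+1)\,\mathrm{Res}_t\,t^jF_j(t).$$
Summed over the two choices of $x$, the right side is a rational function of $(i,\lambda)$. It is regular at $i=0$ for real $\lambda\neq0$, and it takes values in $\mathcal S_v\otimes H^*(J)$. At $i=0$ only the term $j=0$ survives, and this term is (5.3).

*Step 3.* Normalize $p$ by $(p_2,p_0)=0$. Let $D^r_\lambda(\alpha)$ be the expression (5.3) with an extra factor $t^r$ under the residue. For $r\geq0$,
$$\frac{d}{d\lambda}\Big|_{\lambda=0}D^r_\lambda(\alpha)=\pm\, r!\;\alpha\cdot\langle\tau p_0^*,p\rangle_{r+1},\tag{5.4}$$
where the subscript is the complex degree. Indeed, differentiating the factor $\alpha$ gives a polynomial in $t$, which has no residue.

By (5.3) and the case $r=0$ of (5.4), $\mathcal R$ is closed under multiplication by $\eta$. Next,
$$\eta(p+\lambda e^{-t}\tau p_0^*)=\eta(p)-\lambda(p_0,p_0)\,t+\theta,$$
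where $\theta\in H^2(J)$ depends only on $p_0$ and $\lambda$. Therefore
$$\lambda(p_0,p_0)\,D^{r+1}_\lambda(\alpha)=(\eta+\theta)D^r_\lambda(\alpha)-D^r_\lambda(\eta\alpha).$$
By induction, every $D^r_\lambda(\alpha)$ lies in $\mathcal R\otimes H^*(J)$. By (5.4), $\mathcal R$ is closed under multiplication by all components of $\langle\tau p_0^*,p\rangle$. By (2.2), these give all coordinates of $p$ on each $M_w$. As $1\in\mathcal R$, we get $\mathcal S_w=H^*(M_w)$, and (5.2) finishes the proof. ∎

## 6. The intersection product

Mark each $L'_w$ by Lemma 3.3, and give $\mathfrak h(M_w)$ the product marking. Pull-back by the action $J\times M_w\to M_w$ is then distinguished. Let $o=o_w$ be the distinguished $0$-cycle of degree $1$.

**Lemma 6.1.**

1. *Morphisms of modules between tensor products of the $L_w$ are distinguished.*
2. *On a product of spaces $M_w$ and copies of $J$, multiplication by an $\iota$-invariant divisor is distinguished.*
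3. *The morphism $o\colon\mathfrak h(M_w)\to\mathbb 1$ is multiplicative.*

*Proof.* For such a tensor product $L$, the module $\underline{\mathrm{End}}(L)$ is standard, and the same holds if duals are allowed. So endomorphisms of $L$ are distinguished, by Lemma 3.2(1).

For (1), view a nonzero morphism as $f\colon\mathbb 1\to L$. Then $ff^t$ is distinguished. Since $f$ is nonzero in cohomology, there is a distinguished class $y$ with $f^ty=1$, and $f=ff^ty$.

In particular $\iota$ is distinguished. It acts by $(-1)^k$ in weight $k$, by Lemma 2.4. So (2) follows from Lemma 3.2(2).

The operator $e$ differs from the distinguished lift of its realization by a central element, that is, by some $c\colon\mathfrak t\to\mathbb 1$. Thus multiplication by $\mu-c$ is distinguished. So is multiplication by $\mathfrak h^1(J)$. These two motives generate a graded distinguished subalgebra, whose cohomology contains all holomorphic forms. A complement has the form $\ell U(-1)$ with $U$ effective. By Lemma 2.3, a morphism $\mathfrak h(M_w)^{\otimes2}\to\mathbb 1$ is determined on the square of this subalgebra. There $o$ is multiplicative. ∎

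**Theorem 6.2.** *For every primitive $v\in Q$, the product on $\mathfrak h(M_v)$ is distinguished. So are the Chern classes of $M_v$ and the class $\kappa$ on $M_v\times M_v\times J$.*

*Proof.* Complete $v$ to a basis $u,v$ of $Q$ with $(u,v)\geq1$. Let $w$ range over the vectors $v+iu$, with $i\geq0$. By Lemma 4.1(1), the space $\mathbb P$ for the pair $(u,w)$ maps to $M_{u+w}$.

The class $\xi$ is the pull-back of an $\iota$-invariant rational divisor on $M_{u+w}\times M_u\times M_w$. To see this, take determinants of $R\mathrm{Hom}(E_1,-)$ in the universal triangle, where $E_1$ is $\iota$-invariant with nonzero class in $Q$ orthogonal to $u+w$. The same then holds for the divisor by which the universal extension differs from the pull-back of the universal object. By Lemma 6.1, the correspondences
$$Y_r\colon\beta\mapsto\pi_*\big(\xi^r\beta\cap[\mathbb P]^{\rm vir}\big)$$
are distinguished. In particular, by (4.1), all coefficients of $\mathsf S_t(\mathrm{ch}\,\mathcal K)$ are distinguished.

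*The class $\kappa(o_u,o_u)$ is distinguished.* Pull back $\mathsf S_t(\mathrm{ch}\,\mathcal K)$ by the action of $J$, apply the ring homomorphism $o_u\otimes o_w$, and take the logarithm on $J$. This shows that $\kappa(o_u,o_w)$ is distinguished.

Now cut the virtual class of $\mathbb P$ by $o_u\times o_v$ and $\xi^{(u,v)-1}$. We get a $0$-cycle of degree $1$ whose three projections are distinguished. They are therefore $o_u$, $o_v$ and $o_{u+v}$. Additivity at each of its points gives
$$\kappa(o_u,o_u)=\kappa(o_u,o_{u+v})-\kappa(o_u,o_v),$$
as required.

*The induction.* Put $\psi_w=-\kappa(o_u,\mathcal F)\in\mathrm{CH}^*(M_w\times J)$. We show, by induction on $k$ and for all $w$ at once, that the coefficients of
$$\prod_{a=1}^k\mathsf S_{t_a}(\psi_w(j_a))$$
are distinguished on $M_w\times J^k$. The case $k=0$ is clear.

Take the product for $u+w$ and pull it back to $\mathbb P$. After shifting the $t_a$ by a divisor, which Lemma 6.1(2) allows, it becomes
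$$\prod_a\mathsf S_{t_a}(\psi_w(j_a))\cdot\prod_a\mathsf S_{t_a\mp\xi}\big(-\kappa(o_u,\mathcal E)(j_a)\big).$$
Its push-forward against every power of $\xi$ is distinguished. Substitute $\mathcal E=\tau_{-j}o_u$, which is a distinguished ring homomorphism. The second product becomes an invertible series in the $t_a^{-1}$. Its coefficients are polynomials in $\xi$ with distinguished coefficients on $J^{k+1}$, so we may divide by it.

By (4.1), what remains gives the coefficients of
$$\mathsf S_t(\psi_w(j))\prod_a\mathsf S_{t_a}(\psi_w(j_a)),$$
up to a shift of $t$ by an invariant divisor. This completes the induction.

*Conclusion.* Taking logarithms, all polynomials in the components of $\psi_v$ are distinguished. Equivalently, the algebra homomorphism $\rho\colon\mathrm{Sym}(P)\to\mathfrak h(M_v)$ which they define is distinguished, where $P$ is a sum of twists of $\mathfrak h(J)^\vee$. It is surjective in cohomology, by Lemma 2.4 and (2.2). So it has a distinguished section $\rho'$, and the product on $\mathfrak h(M_v)$ equals $\rho\circ\mathrm{mult}\circ(\rho'\otimes\rho')$.

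Formula (2.1) expresses $\kappa$ on $M_v^2\times J$ in terms of $\psi_v$, so it is distinguished. Its restriction to the diagonal and to $0\in J$ is $2-\mathrm{ch}(T_{M_v})$. ∎

*Proof of Theorem 1.* The algebra $\mathfrak h(K_v)^\Gamma$ is the distinguished subalgebra of $\mathfrak h(M_v)$ corresponding to $\mathfrak h^0(J)$, and it contains the Chern classes. By Proposition 2.2, the theorem holds for a very general member of every component of the polarized moduli space. The marking uses only the intermediate Jacobian, which forms an abelian scheme over any smooth polarized family. Spread out the marking over a generically finite cover and specialize. Rational equivalences and symmetrically distinguished cycles are preserved by specialization, so the theorem holds for every member. ∎

## 7. The non-invariant part

After extending coefficients, write $\mathfrak h(K)=\bigoplus_\chi\mathfrak h_\chi$, where $\chi$ runs over the characters of $\Gamma$.

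### 7.1. Fixed loci

**Proposition 7.1.** *Let $K$ be very general polarized, and let $\gamma\in\Gamma$ have prime order $q$. Then $\mathfrak h(K^\gamma)^\Gamma$ is of abelian type. There is a marking as in Theorem 1 for which the push-forward of the total Chern class of $K^\gamma$ is distinguished.*

*Proof.* Choose the family so that $\mathcal A^\gamma$ is admissible, and denote its constructions by primes. The forgetful functor gives $f\colon M'_{v'}\to M_v$. This is an étale cover of $M_v^\gamma$, as one sees on the special fibre. The first assertion follows from Lemma 2.4.

On a common isogeny cover of $J$ and $J'$, adjunction gives $(f\times f)^*\kappa=q\kappa'$, up to an invariant twist. Here we use that torsion translations act trivially on Chow groups of abelian varieties.

Put $\zeta=f_*o'$. It is multiplicative and $\iota$-invariant, and $\kappa(\zeta,\zeta)$ is distinguished by Theorem 6.2 for $\mathcal A^\gamma$. Write $\zeta=o+\zeta_2+\zeta_4+\cdots$ according to weight. Then
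$$\kappa(\zeta_2,o)+\kappa(o,\zeta_2)=0.$$
Since $\zeta$ kills $\mathfrak h^1(J)$, it kills $\mathfrak h^2(J)$. So $\zeta_2$ is determined by its restriction to $\mathfrak t$. By (2.2), the left side above is obtained from this restriction by the distinguished lift of the injective map $x\mapsto x\otimes v\pm v\otimes x$. Thus $\zeta_2=0$. As in Lemma 6.1(3), multiplicativity now forces $\zeta=o$.

Therefore $f^*\kappa(o,-)=q\kappa'(o',-)$ is distinguished. The components of $\kappa(o,-)$ generate $\mathfrak h(M_v)$, so $f^*$ and $f_*$ are distinguished. Apply $f_*$ to the Chern classes of $M'_{v'}$. ∎

### 7.2. Abelianity

**Proposition 7.2.** *Let $K$ be very general polarized, and let $\chi$ have order $d>1$. There are an abelian surface $\widehat A$, a very general polarized $K'$ of $\mathrm{Kum}^n$-type, and a translation $g$ of $K'$ of order $d$, such that $\mathfrak h_\chi$ is a summand of a sum of twists of $\mathfrak h(K'^g)^{\Gamma}\otimes\mathfrak h(\widehat A)$.*

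*Proof.* We adapt Markman's deformation of Fourier–Mukai kernels [M24]. Transport the polarization to a variety $K_0=K^n(A)$, with $A$ chosen so that it is a Hodge class in the positive cone. Put $K_0'=K^n(\widehat A)$, and
$$X=A^{[N]}=(K_0\times A)/\Gamma,\qquad X'=\widehat A^{[N]}.$$
The Poincaré bundle and the Bridgeland–King–Reid–Haiman equivalences give an equivalence between $X$ and $X'$ with locally free kernel $\mathcal P$. It carries tensor product with $g\in\mathrm{Pic}^0(X)=\widehat A$ to translation by $g$. The character $\chi$ corresponds to such a $g$ of order $d$.

Twist $\mathrm{ch}(\mathcal P)$ to remove the components of $c_1$ in $H^2(K_0)$ and $H^2(K'_0)$. Let $\Phi$ be the resulting cohomological transform. By Taelman [Ta], it conjugates the Looijenga–Lunts–Verbitsky algebras of $X$ and $X'$. Each is $\mathfrak{so}(4,5)\times\mathfrak{so}(4,4)$, so it matches the algebras of $K_0$ and $K_0'$.

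The class $\Phi(\mathrm{pt})$ is an extremal vector of nonzero rank, hence a multiple of the exponential of a class of degree $2$. By our normalization, this class comes from $\widehat A$. The same holds for $\Phi^{-1}(\mathrm{pt})$. Thus $\Phi$ exchanges the opposite parabolic subalgebras defined by the gradings, and identifies $\mathfrak{so}(H^2(K_0))$ with $\mathfrak{so}(H^2(K'_0))$.

These algebras contain the Weil operators. By local Torelli, every small deformation $K_t$ of $K_0$ therefore determines a deformation $K_t'$ for which $\Phi$ remains Hodge on
$$X_t\times X_t'=(K_t\times A)/\Gamma\times(K'_t\times\widehat A)/\Gamma.$$
The bundle $\mathcal P$ is semiregular. By the semiregularity theorem for twisted sheaves [BF, Pr, Pe], its deformation space is smooth over the base. The finite group $\langle g\rangle$ acts on this space, and its fixed locus is also smooth over the base. So there is a twisted bundle $\mathcal P_t$ on which translation by $g$ acts as tensor product with $g\in\mathrm{Pic}^0(X_t)$. For small $t$ it still gives an equivalence. Take $t$ very general in the Hodge locus of the polarization; both $K_t$ and $K'_t$ are then projective.

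Put $\widetilde X=K_t\times A$. Push $\mathcal P_t^\vee\boxtimes\mathcal P_t$ forward along $X'_t$, and pull back to $\widetilde X^2$. Up to shift, we obtain the sum of the structure sheaves of the graphs of all $\gamma\in\Gamma$. The element $g$ acts on the summand indexed by $\gamma$ by $\chi(\gamma)$, up to a constant and to replacing $\chi$ by its inverse.

The equivariant Chern character is thus the projector onto $\mathfrak h(\widetilde X)_\chi$, composed with multiplication by an invertible class. By the Lefschetz–Riemann–Roch formula, it factors through twists of $\mathfrak h(X_t'^g)=\mathfrak h(K_t'^g)^\Gamma\otimes\mathfrak h(\widehat A)$. ∎

### 7.3. Proof of Theorem 2 when $n+1$ is prime

By specialization we may take $K$ very general. Mark $\mathfrak a=\mathfrak h(K)^\Gamma$ by Theorem 1. The distinguished $0$-cycle $o$ is a multiple of $c_{2n}(K)$, so it does not depend on the marking.

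If $\chi$ has order $N$, then $H^*(K)_\chi$ is one-dimensional, of type $(n,n)$ [GS]. A translation of order $N$ has finitely many fixed points. By Proposition 7.2, the Lefschetz theorem on $\widehat A$ and nilpotence, we get $\mathfrak h_\chi\cong\mathbb 1(-n)$. This marks $\mathfrak h(K)$.

It remains to show that the trilinear intersection form is distinguished. On three nontrivial characters it lies in $\mathrm{Hom}(\mathbb 1(-3n),\mathbb 1(-2n))=0$. On $\mathfrak a\otimes\mathfrak h_\chi\otimes\mathfrak h_{\bar\chi}$ it is given by a $0$-cycle. Up to a scalar, this is the restriction to the diagonal of the projector onto $\mathfrak h_\chi$, namely
$$\frac1{|\Gamma|}\sum_{\gamma\in\Gamma}\bar\chi(\gamma)\,c_{\rm top}(K^\gamma).\tag{7.1}$$
Each term is a multiple of $o$, by Theorem 1 and Proposition 7.1. ∎

### 7.4. Proof of Theorem 2 for sixfolds

Let $n=3$, with $K$ very general. We use the companion manifolds of [FF1, §2]. There are sixteen fourfolds $W_a\subset K$, indexed by $a\in\Gamma[2]$, with $\gamma W_a=W_{a+2\gamma}$. Each is fixed pointwise by an involution which acts on $\mathfrak a$ as $\iota$. They meet transversally in K3 surfaces $V_{ab}$ and in sets $Z_{abc}$ of four points. For $0\neq g\in\Gamma[2]$, the fixed locus $K^g$ is the union of the $V_{ab}$ with $a+b=g$.

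We also use two cohomological facts [GS, Fl1].

* The classes $[W_a]$ are linearly independent. For $\chi$ of order $2$, the space $H^*(K)_\chi$ has dimensions $1,7,1$ in degrees $4,6,8$.
* The $\Gamma$-invariant classes in $H^8$ which remain Hodge on all deformations form a plane. It is spanned by $c_2^2$ and $c_4$: their Fujiki constants are $1920$ and $480$, whereas $c_2^3=30208$ and $c_2c_4=6784$.

For $\chi$ of order at most $2$, viewed as a character of $\Gamma[2]=2\Gamma$, put $w_\chi=\sum_a\chi(a)[W_a]$. If $\chi$ has order $2$, hard Lefschetz shows that $w_\chi$ generates $H^*(K)_\chi$. By Propositions 7.1 and 7.2, $\mathfrak h_\chi$ is of abelian type. So multiplication by $w_\chi$ is a split surjection $\mathfrak a(-2)\to\mathfrak h_\chi$.

Characters of order $4$ give $\mathbb 1(-3)$, as before. In particular $\Gamma$ acts trivially on $\mathrm{CH}_0(K)$. By Proposition 7.1, each $[K^g]$ is a combination of $c_2^2$ and $c_4$ in the Chow ring, and each $c_2(V_{ab})$ pushes forward to a multiple of $o$.

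*The squares $w_\chi^2$.* Write $\mathfrak a^k$ for the part of weight $k$. The class $w_1$ is even under $\iota$. It annihilates $\mathfrak a^3$, since odd classes restrict to zero on each $W_a$.

The annihilator of $H^3(K)$ contains no holomorphic form of degree at most $4$, because $\sigma^2$ is injective on $H^{1,2}$. By Lemma 2.3, the part of $w_1$ of weight at most $4$ is therefore distinguished, and lies in weight $4$. The part of weight at least $6$ contributes to $w_1^2$ only in $\mathrm{CH}^4(\mathfrak a^{10}\oplus\mathfrak a^{12})$, which vanishes by the same lemma. So $w_1^2$ is distinguished.

The difference $w_\chi^2-w_1^2$ is a combination of the $[K^g]$. Hence $w_\chi^2$ is distinguished. The motive $\mathfrak h_\chi$ is thus the quotient of $\mathfrak a(-2)$ by the radical of a distinguished pairing. This marks $\mathfrak h_\chi$, and makes the trilinear form on $\mathfrak a\otimes\mathfrak h_\chi\otimes\mathfrak h_\chi$ distinguished.

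*Characters of order $4$.* A symplectic involution of a K3 surface acts trivially on $\mathrm{CH}_0$ [V12]. Its graph therefore differs from the diagonal by products of divisors. By [BV], the sum of its fixed points is a multiple of $c_2$.

Apply this to an element $\gamma$ of order $4$, acting on the fixed locus of its square. We find that $[K^\gamma]$ is a multiple of $o$, so (7.1) is distinguished. The trilinear forms on characters of orders $(4,4,4)$ and $(2,4,4)$ vanish, since $\mathrm{Hom}(\mathfrak h_\chi,\mathbb 1)=0$ for $\chi\neq1$.

*Three characters of order $2$.* We must show that $w_\chi w_{\chi'}w_{\chi''}$ is a multiple of $o$ when $\chi''=\chi\chi'$. The difference $w_\chi w_{\chi'}-w_1w_{\chi''}$ is a combination of the $[V_{ab}]$. For reasons of weight, the product of $w_1$ with a distinguished class in $\mathrm{CH}^4(\mathfrak a)$ is distinguished. This applies to $w_1w_{\chi''}^2$. It therefore suffices to treat the cycles $[V_{ab}][W_c]$.

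If $c\neq a,b$, this cycle is $Z_{abc}$. Together with $Z_{a,b,a+b+c}$, it forms the fixed locus of a symplectic involution of $V_{ab}$. The two halves are exchanged by any $\gamma$ with $2\gamma=a+b$. So each is a multiple of $o$.

The same $\gamma$ exchanges the cases $c=a$ and $c=b$. The sum over all $c$ is $[V_{ab}]w_1=\frac18[K^{a+b}]w_1$, which is a multiple of $o$. These last two cycles are therefore multiples of $o$ as well. ∎
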